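\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set up}
\newtheorem{constr}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\w}{\omega}
\newcommand{\sm}{\setminus}
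\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Canonical bundle formula for K\"ahler fibrations]
{On the canonical bundle formula for generalized K\"ahler pairs and non-projective fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Hacon and P\u{a}un that the base of a generalized log Calabi--Yau fibration of K\"ahler varieties is again a generalized pair. The fibration need not be projective, and the varieties need not be compact. We give applications to Lelong numbers of the moduli part and to singularities of the base.
\end{abstract}

\maketitle

\section{Introduction}

All spaces in this paper are complex analytic. A \emph{class} is an element of the real Bott--Chern group $H^{1,1}_{\rm BC}$. A \emph{fibration} is a proper surjective holomorphic map with connected fibers between normal varieties.

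Our main result is the following theorem, conjectured by Hacon and P\u{a}un \cite[Conjecture 2.1]{HP}.

\begin{thm}[Canonical bundle formula]\label{main}
Let $f:X\to Y$ be a fibration of normal K\"ahler varieties, and let $Y\to S$ be a proper morphism. Let $p:\wt X\to X$ be a projective resolution, $\wt B$ an $\BR$-divisor on $\wt X$ with simple normal crossing support, and $\beta$ a class on $\wt X$. Assume the following.
\begin{itemize}
\item[(1)] $B=p_*\wt B$ is effective.
\item[(2)] The components of $\wt B$ dominating $Y$ have coefficients $\le1$.
\item[(3)] $\beta$ is nef over $S$, that is, nef on every fiber of $\wt X\to S$.
\item[(4)] $K_{\wt X}+\wt B+\beta=p^*f^*\gamma$ for a class $\gamma$ on $Y$.
\end{itemize}
For a resolution $\pi:Y'\to Y$, let $B_{Y'}$ be the discriminant of $(\wt X,\wt B)$ (see \ref{disc}), and define the moduli part by
$$
M_{Y'}=\pi^*\gamma-K_{Y'}-B_{Y'}.
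$$
Then, over any relatively compact open subset of $S$, there is a projective resolution $\pi:Y'\to Y$ such that
\begin{itemize}
\item[(i)] $M_{Y''}$ is the pull-back of $M_{Y'}$ for every higher resolution $Y''\to Y'$;
\item[(ii)] $M_{Y'}$ is nef over $S$.
\end{itemize}
The divisor $B_Y=\pi_*B_{Y'}$ is effective, so that $(Y,B_Y+M)$ is a generalized pair over $S$. It is generalized lc (resp.\ klt) if $(X,B+\beta)$ is.
\end{thm}

\begin{rem}
The generalized pair $(X,B+\beta)$ is called generalized lc (resp.\ klt) if all coefficients of $\wt B$ are $\le 1$ (resp.\ $<1$). Relative compactness in $S$ is part of the setting of \cite{HP}. When $S$ is a point, the theorem concerns an arbitrary fibration of compact K\"ahler varieties, and $M_{Y'}$ is a nef class.
\end{rem}

For projective varieties, the formula goes back to Kawamata \cite{Ka}, Ambro \cite{Am04} and Fujino--Gongyo \cite{FG}, and it was extended to generalized pairs by Filipazzi \cite{Fi}. Hacon and P\u{a}un treated the case in which $f$ is projective and $X$ is compact \cite[Theorem 2.3]{HP}. Hashizume \cite{Ha1}, \cite{Ha2} treated non-compact bases, for projective morphisms and nef parts given by $\BR$-divisors. For non-projective $f$ and $\beta=0$, Jiang \cite{Ji} studied klt-trivial fibrations over a projective base, and \cite{OA} proves descent and even semi-ampleness when $X,Y$ are compact K\"ahler manifolds and $B$ is a rational simple normal crossing boundary. A canonical bundle formula is also an ingredient of the K\"ahler minimal model program of Hacon and Xie \cite{HX}, where it is applied to Mori fiber spaces. As far as we know, the conjecture was open for non-projective $f$ with a general nef part.

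Projectivity enters \cite{HP} through weak semistable reduction. We use toroidalization only for projective varieties, and we use neither \cite[Theorem 2.3]{HP} nor the minimal model program. As in \cite{Fi}, we factor $f$ into simpler fibrations. Our factorization $X\dashrightarrow W\to Y$ is the relative rational quotient, and each factor is studied through fiber integrals.

The first factor is projective on a suitable model. Over a bundle of frames it is induced from an algebraic family, which gives one of the two inequalities needed for (i). The other inequality, and nefness, come from Bergman kernels. On the second factor, Ou's characterization of uniruled manifolds \cite{Ou} forces the nef part to come from the base. What remains is a Hodge metric, and (i) follows from the vanishing of its Lelong numbers.

Once (i) is known, the last argument can be reversed, and we obtain a metric version of the theorem.

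\begin{thm}[{=Theorem \ref{metric}}]\label{metric-intro}
In Theorem \ref{main}, suppose that the coefficients in (2) are $<1$, and that $\beta$ contains a closed positive current all of whose Lelong numbers vanish. Then $M_{Y'}$ contains such a current too.
\end{thm}

Statements of this type were proved for projective fibrations by Kim \cite{Ki} and Takayama \cite{Ta} when $\beta=0$, and by Gongyo--Takayama \cite{GT} when $\beta$ is a $\BQ$-line bundle on a projective variety. See \cite{HP} for smooth positive $\beta$. As a second application, we show in Corollary \ref{anti} that the base of a K\"ahler fibration of a klt pair with relatively nef anti-log canonical class is locally of klt type.

\section{Preliminary}

\subsection{Geometric preliminary}

Since the conclusion of Theorem \ref{main} concerns a relatively compact open set, we may shrink the base slightly a finite number of times, and we do so without mention. Thus divisors have finitely many components, and spaces projective over K\"ahler spaces are K\"ahler. By \cite{Hi}, every modification is dominated by a projective one. Moreover, every proper surjective map of varieties $T\to Y$ has a \emph{flattening}: a projective resolution $Y'\to Y$ such that the main component of $T\times_YY'$ is flat over $Y'$.

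A point is \emph{general} (resp.\ \emph{very general}) if it lies outside one (resp.\ countably many) nowhere dense closed analytic subsets. We abbreviate simple normal crossing to snc.

\begin{notation}\label{disc}
Let $f:X\to Y$ be a fibration of manifolds and $B$ an $\BR$-divisor on $X$. We write $B=B^+-B^-=B^h+B^v$ for the decompositions by sign and into horizontal and vertical parts. Assume that $(X,B)$ is sub-lc over a dense Zariski open subset of $Y$. We denote by $\Sigma\subset Y$ a nowhere dense analytic subset outside which $f$ is smooth and a log resolution of $(X,B)$ is smooth over $Y$ together with all its strata. We enlarge $\Sigma$ when needed.

For a prime divisor $Q\subset Y$, let $a_Q$ be the largest real number $a$ such that $(X,B+af^*Q)$ is sub-lc over a general point of $Q$. The \emph{discriminant} is $B_Y=\sum(1-a_Q)Q$.

A \emph{local model} of $Y$ is a modification $\pi:Y'\to U$ of an open set $U\subset Y$, with $Y'$ smooth. It induces a fibration $f':X'\to Y'$ from a resolution of the main component of $X\times_YY'$. We give $X'$ the crepant pull-back $B'$ of $B$, and denote its discriminant by $B_{Y'}$. The divisor
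$$
D(\pi)=\pi^*B_Y-K_{Y'/Y}-B_{Y'}
$$
is $\pi$-exceptional. We say that \emph{the discriminant descends on $Y$} if $D(\pi)=0$ for every local model. It then descends on every local model of $Y$.
\end{notation}

\begin{lem}\label{compose}
Let $g:X\to W$ and $h:W\to Y$ be fibrations of manifolds, with $(X,B)$ sub-lc over a dense Zariski open subset of $Y$. Suppose that the discriminant of $(X,B)$ descends on $W$. Then $(W,B_W)$ is sub-lc over the same subset, and $(X,B)$ and $(W,B_W)$ have the same discriminant on every local model of $Y$.
\end{lem}

\begin{proof}
It suffices to show, on any local model of $W$ and for any $\BR$-divisor $D$ on it, that $(X,B+g^*D)$ is sub-lc if and only if $(W,B_W+D)$ is. Adding $g^*D$ to $B$ adds the pull-back of $D$ to each discriminant, so we may take $D=0$. By descent, $(W,B_W)$ is sub-lc if and only if $a_Q\ge0$ for every prime divisor $Q$ on every local model. This holds if $(X,B)$ is sub-lc. The converse holds because, after a flattening, each vertical prime divisor on a log resolution of $(X,B)$ dominates such a $Q$.
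\end{proof}

We shall compute discriminants on arcs, because this is compatible with base changes which are not dominant.

\begin{dfn}\label{arc}
In the situation of \ref{disc}, let $n=\dim X-\dim Y$, and let $\rho:T\to Y$ be a holomorphic map from a connected manifold with $\rho(T)\not\subset\Sigma$. Let $X_T$ be a resolution of the main component of $X\times_YT$, with projection $q:X_T\to X$. Both $K_{X_T/T}$ and $q^*K_{X/Y}$ receive a generically bijective map from $q^*\Omega^n_{X/Y}$. Hence $K_{X_T/T}=q^*K_{X/Y}+R$ for a well-defined divisor $R$. The \emph{base change} of $B$ is
$$
B^T=q^*B-R.
$$
This operation is transitive, up to crepant modifications. For a local model it gives $B^{Y'}=B'+f'^*K_{Y'/Y}$.

An \emph{arc} is a holomorphic germ $c:(\BC,0)\to Y$ whose image is not contained in $\Sigma$. We let $\lambda(c)$ be the coefficient of $0$ in the discriminant of the base change $(X_c,B^c)$. A property holds for \emph{general arcs} if it holds for all arcs not contained in some nowhere dense closed analytic subset.
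\end{dfn}

The function $\lambda$ has the following properties.
\begin{itemize}
\item[(A1)] $\lambda(c)=0$ if $c(0)\notin\Sigma$, and $\lambda(c(t^e))=e\lambda(c)$ for $e\ge1$.
\item[(A2)] Let $Q$ be a prime divisor on a local model $\pi:Y'\to U$, and let $c$ be transversal to $Q$ at a general point. Then $\lambda(\pi\circ c)=\mult_Q(B_{Y'}+K_{Y'/Y})$.
\end{itemize}
The formula in (A1) is the invariance of the sub-lc property under finite crepant pull-back, as in \cite[Theorem 3.2]{Am99}. For (A2), take a log resolution of $B^{Y'}+f'^*Q$. Near a general point of $Q$, each stratum is smooth over $Y'$ or over $Q$. The preimage of $c$ is therefore smooth, and it carries an snc divisor with the same coefficients and multiplicities.

We need two forms of negativity.

\begin{lem}\label{zar}
Let $f:X\to Y$ be a fibration of manifolds of relative dimension $n\ge1$, and $\w$ a K\"ahler form on $X$. Let $Q\subset Y$ be a prime divisor with $f^{-1}(Q)$ snc. Over a small ball around a general point $q\in Q$, write $f^*Q=\sum w_iP_i$ and $F_i=P_i\cap X_q$. There is a constant $C$, independent of $q$, with the following property. If $\delta\ge0$ and $x_j\in\BR$ satisfy
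$$
\Big(\sum\nolimits_j x_jw_jP_j\Big)\cdot F_i\cdot\w^{n-1}\le\delta\quad\text{for all } i,
$$
then $|x_i-x_j|\le C\delta$ for all $i,j$.
\end{lem}

\begin{proof}
The matrix $c_{ij}=w_iw_j\,P_j\cdot F_i\cdot\w^{n-1}$ is symmetric and has zero row sums. For $i\ne j$ we have $c_{ij}\ge0$, with strict inequality when $F_i$ meets $F_j$. The numbers $y_i=\sum_jc_{ij}(x_j-x_i)$ satisfy $y_i\le w_i\delta$ and $\sum y_i=0$, so $|y_i|\le\delta\sum w_j$. As $X_q$ is connected, the kernel of $(x_j)\mapsto(y_i)$ consists of the constant vectors. Finally, the matrix does not depend on the general point $q$, up to a permutation of indices.
\end{proof}

\begin{lem}\label{neg}
Let $\pi:U'\to U$ be a projective modification with $U'$ smooth and $U$ normal. If $D\ne0$ is effective and $\pi$-exceptional, then some component of $D$ is covered by $\pi$-contracted curves $C$ with $D\cdot C<0$.
\end{lem}

This is \cite[Lemma 3.6.2]{BCHM}. Its proof, by cutting down to a surface, is local on $U$ and applies to analytic spaces.

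\subsection{Analytic preliminary}

A class $\alpha$ on a K\"ahler manifold is \emph{nef on} a compact analytic subset $Z$ if its pull-back to every compact K\"ahler manifold mapping into $Z$ is nef. This agrees with the usual notion, see \cite[\S2]{DHP}. We use the following facts.
\begin{itemize}
\item[(N1)] $\alpha$ is nef on $Z$ if each irreducible subvariety of $Z$ is the image of a compact K\"ahler manifold on which $\alpha$ is pseudo-effective (\cite{Pa}, \cite[Theorem 2.36]{DHP}). In particular, nefness can be checked after a proper surjective pull-back.
\item[(N2)] If $\alpha$ is nef on $Z$, $\w$ is a K\"ahler form and $\ep>0$, then $\alpha+\ep\w$ contains a K\"ahler form on some neighborhood of $Z$ (\cite[Proposition 3.3]{DP}, \cite{CT}).
\item[(N3)] Let $Z$ be irreducible. Suppose that $\alpha$ contains, near $Z$, a closed positive current whose Lelong number vanishes at some point of $Z$. Then $\alpha$ is pseudo-effective on a resolution of $Z$.
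\end{itemize}
For (N3), approximate the current near $Z$ by currents with analytic singularities, with no larger Lelong numbers and arbitrarily small loss of positivity \cite[Proposition 3.7]{De}. These can be restricted to $Z$.

For a pseudo-effective class $\alpha$ on a compact K\"ahler manifold $F$ and a prime divisor $P$, let $\nu(\alpha,P)$ be the minimal multiplicity of Boucksom \cite[\S3]{Bo}. It is lower semicontinuous in $\alpha$. It is at most the generic Lelong number $\nu(T,P)$ of any closed positive current $T\in\alpha$. For a big $\BQ$-divisor, it is the asymptotic multiplicity of $P$ in the fixed parts. The class $\alpha$ is \emph{modified nef} if $\nu(\alpha,P)=0$ for all $P$. It is then pseudo-effective on every prime divisor.

\begin{dfn}
An effective $\BR$-divisor $E$ on $F$ is \emph{rigid} if $\nu(E,P)=\mult_PE$ for all $P$.
\end{dfn}

Such divisors are called exceptional in \cite{Bo}. By \cite[\S3.3]{Bo}, $E$ is rigid if and only if no non-zero effective divisor supported on $E$ is modified nef. In particular, every effective divisor supported on a rigid one is rigid. If $E$ is rigid, then $[E]$ is the only closed positive current in its class, and the classes of the components of $E$ are linearly independent.

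\begin{lem}\label{rigid}
Let $F'$ be a compact K\"ahler manifold.

(1) Let $p:F'\to F$ be a projective modification of a normal variety, and let $\Gamma\ge0$ be $p$-exceptional. Then $\Gamma$ is rigid. If $F$ is a K\"ahler manifold and $E$ is rigid on $F$, then $p^*E+\Gamma$ is rigid.

(2) Let $g:F'\to F$ be a fibration onto a K\"ahler manifold, and $E\ge0$. If $g^*E$ is rigid, so is $E$.
\end{lem}

\begin{proof}
(1) Let $D\ge0$ be modified nef and supported on the divisor in question. In the second case $p_*D$ is modified nef, hence zero. So in both cases $D$ is $p$-exceptional, and $D=0$ by Lemma \ref{neg}.

(2) If $P\subset F'$ dominates the prime divisor $Q\subset F$, then pulling back currents gives $\nu(g^*E,P)\le\mult_P(g^*Q)\,\nu(E,Q)$.
\end{proof}

The next lemma is the H\"older argument used in \cite[\S2.2]{GT}.

\begin{lem}\label{holder}
Let $\vph$ be quasi-psh near $0\in\BC^N$, with Lelong number zero at $0$. Then $e^{-\vph}\prod|z_i|^{-2b_i}$ is integrable near $0$ if and only if all $b_i<1$.
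\end{lem}

\begin{proof}
The condition is necessary because $\vph$ is bounded above. If it holds, choose $r>1$ with all $rb_i<1$. By Skoda's theorem, each power of $e^{-\vph}$ is integrable on some neighborhood of $0$. We conclude by H\"older's inequality.
\end{proof}

Vanishing of Lelong numbers is preserved by pull-back under modifications \cite[Theorem 2]{Fa}. We also need the positivity of relative Bergman kernels.

\begin{thm}[\cite{BP}, \cite{PT}, \cite{Cao}; see also {\cite[\S2]{Wa}}]\label{bergman}
Let $f:X\to Y$ be a fibration of manifolds with $X$ K\"ahler, let $m\ge1$, and let $(L,h_L)$ be a line bundle with a semi-positively curved singular metric. For general $y$ and $s\in H^0(X_y,mK_{X_y}+L)$, put $\|s\|^{2/m}=\int_{X_y}(|s|^2h_L)^{1/m}$. Suppose that some $s\ne0$ has finite norm for almost every $y$. Then $\sup_{\|s\|\le1}\log|s|^2$ agrees almost everywhere with the weight of a semi-positively curved singular metric on $mK_{X/Y}+L$, defined on the whole of $X$.
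\end{thm}

\section{Fiber integrals}

\subsection{Lelong numbers and the discriminant}

We first relate descent to Lelong numbers. The comparison of integrability thresholds used here is due to Kim \cite{Ki}. Twists with vanishing Lelong numbers were considered in \cite{GT}.

\begin{prop}\label{lelong}
In the situation of \ref{disc}, assume that $(X,B)$ is sub-klt over $Y\sm\Sigma$. Let $\mu$ be a relative volume form given locally by
$$
\mu=e^{-\vph}|s_B|^{-2}|\kappa|^2,
$$
where $\kappa$ generates $K_{X/Y}$, $s_B$ is a multi-valued equation of $B$, and $\vph$ is quasi-psh with vanishing Lelong numbers. Put $u(y)=-\log\int_{X_y}\mu$. Suppose that $u$ agrees almost everywhere on $Y\sm\Sigma$ with an $\eta$-psh function, where $\eta$ is a smooth closed real $(1,1)$-form on $Y$. Then $u\in L^1_{\rm loc}(Y)$, and
$$
\Theta=\eta+dd^cu-[B_Y]
$$
is a closed positive current with no mass on divisors. The discriminant descends on $Y$ if and only if all Lelong numbers of $\Theta$ vanish.
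\end{prop}

\begin{proof}
Let $\{t=0\}$ be a divisorial component of $\Sigma$. Integrate $\mu$ over a coordinate polydisc at a general point of a prime divisor dominating it. Since $\vph$ is bounded above, this gives $e^{-u}\ge c|t|^{2N}$ near a general point of $\{t=0\}$, for some $c,N>0$. By the extension theorems for psh functions, $u$ is locally on $Y$ an $\eta$-psh function minus $N\log|t_\Sigma|^2$, where $t_\Sigma$ defines the divisorial part of $\Sigma$. So $u$ has a generic Lelong number $\nu_Q\in\BR$ along every prime divisor $Q$ on a local model $\pi:Y'\to U$.

Let $b=\mult_Q(B_{Y'}+K_{Y'/Y})$, and write $Q=\{t=0\}$ near a very general point $q\in Q$. The function $\pi^*u-\nu_Q\log|t|^2$ is quasi-psh with Lelong number zero at $q$. By Lemma \ref{holder}, $e^{-\pi^*u}|t|^{-2s}$ is integrable near $q$ if and only if $s<1-\nu_Q$.

On the other hand, $e^{-\pi^*u}$ is the fiber integral of a form of the same type as $\mu$, with $B$ replaced by $B^{Y'}$. Apply Fubini's theorem, and Lemma \ref{holder} on a log resolution. The same function is then integrable if and only if $(X',B^{Y'}+sf'^*Q)$ is sub-klt over $q$, that is, $s<1-b$. Hence $\nu_Q=b$.

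Taking $\pi=\mathrm{id}$ proves the assertion on $\Theta$. In general we obtain
$$
\nu(\pi^*\Theta,Q)=-\mult_QD(\pi).
$$
If the Lelong numbers of $\Theta$ vanish, so do those of $\pi^*\Theta$, and $D(\pi)=0$. For the converse, let $\pi$ be the blow-up of a point.
\end{proof}

\subsection{Bergman kernels for a nef twist}

The following form of our hypotheses is stable under the operations we need.

\begin{setup}\label{su}
Let $f:X\to Y$ be a fibration of K\"ahler manifolds, $B$ an $\BR$-divisor and $\beta$ a class on $X$. We consider four conditions.
\begin{itemize}
\item[(a)] $K_X+B+\beta=f^*\gamma$ for a class $\gamma$ on $Y$.
\item[(b)] $(X,B)$ is sub-lc over a dense Zariski open subset of $Y$.
\item[(c)] $B^-|_F$ is rigid for a very general fiber $F$.
\item[(d)] $\beta$ is nef on every fiber of $f$.
\end{itemize}
We put $M_Y=\gamma-K_Y-B_Y$. On a local model we have
\begin{equation}\label{MD}
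M_{Y'}=\pi^*M_Y+D(\pi).
\end{equation}
The four conditions persist under projective modifications of $X$ and $Y$, where $B$ is pulled back crepantly. For (c) this is Lemma \ref{rigid}\,(1).
\end{setup}

A nef class need not contain a current with vanishing Lelong numbers, so Proposition \ref{lelong} does not apply to it. For a projective fibration, we perturb $\beta$ and use Bergman kernels instead. Treating a transcendental class as a line bundle locally over the base follows \cite{CaH} and \cite{HP}.

\begin{constr}\label{con}
Let $g:X\to W$ be a projective fibration of K\"ahler manifolds satisfying (a) and (b), with $\Supp B$ snc. Let $A$ be a $g$-ample line bundle. For a horizontal component $P$ of $B^-$, put
$$
\sigma_P=\nu(B^-|_G,P_G),
$$
where $G$ is a very general fiber and $P_G$ is a component of $P\cap G$. This number is a limit of normalized multiplicities of $P_G$ in the fixed parts of countably many linear systems. For general $G$, each of these multiplicities is the order along $P$ of a relative base ideal. Hence $\sigma_P$ is independent of the choices, and (c) holds if and only if $\sigma_P=\mult_PB^-$ for all $P$.

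Let $Z\subset W$ be a compact analytic subset such that $\beta$ is nef on $g^{-1}(Z)$. We work over a fixed relatively compact neighborhood of $Z$. Choose a K\"ahler form $\w_W$ such that $A+g^*\w_W$ contains a K\"ahler form $\w$, and choose a smooth form $\eta\in\gamma-K_W$.

For a small rational $\ep>0$, take $\BQ$-divisors $0\le\Delta\le B^+$ and $E\ge B^-$ with the following properties: $\Supp E=\Supp B^-$; the integral coefficients of $B^-$ are unchanged in $E$; the horizontal coefficients of $\Delta$ are $<1$; and $B^+-\Delta$ and $E-B^-$ have coefficients $\le\ep^2$. By (N2), the class $\beta+(B-\Delta+E)+\ep\w$ contains a K\"ahler form $\theta$ over a neighborhood $U_\ep$ of $Z$. By (a), the $\BQ$-line bundle
$$
L=E+\ep A-K_{X/W}-\Delta
$$
has a smooth metric $h_L$ over $U_\ep$ with curvature $\theta-g^*(\eta+\ep\w_W)$. For $m$ large and divisible, a general fiber $G$, and $s\in H^0(G,m(E+\ep A))$, we put
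$$
\|s\|^{2/m}=\int_G\frac{|s|^{2/m}h_L}{|s_\Delta|^2},
\qquad
\psi=\sup_{\|s\|\le1}\frac1m\log|s|^2 .
$$
Thus $\psi$ is the weight of a singular metric on $E+\ep A$.
\end{constr}

\begin{lem}\label{current}
The formula $T_\ep=dd^c\psi+g^*(\eta+\ep\w_W)$ defines a closed positive current on $g^{-1}(U_\ep)$ in the class $E+\ep\w+g^*\eta$. For a suitable choice of $m=m(\ep)$, its generic Lelong number $e_P$ along each horizontal component $P$ of $B^-$ tends to $\sigma_P$ as $\ep\to0$.
\end{lem}

\begin{proof}
Let $\chi$ be a local potential of $\eta+\ep\w_W$. The metric $h_Le^{-g^*\chi}|s_\Delta|^{-2}$ on $L+\Delta$ is semi-positively curved. Using it in the definition of the norm replaces $\psi$ by $\psi+g^*\chi$. The first assertion thus follows from Theorem \ref{bergman}.

Over a dense Zariski open set, $g$ is log smooth and the spaces $H^0(G,m(E+\ep A))$ form a vector bundle. The function $\|\cdot\|$ is continuous on this bundle, since the horizontal coefficients of $\Delta$ are $<1$. It is homogeneous, and positive off the zero section. So locally $\psi=\frac1m\log\sum|s_j|^2+O(1)$ for a frame $(s_j)$. Therefore $me_P$ is the multiplicity of $P_G$ in the fixed part of $|m(E+\ep A)|_G|$.

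Fix a very general $G$, and choose $m$ so that $e_P$ is within $\ep$ of $\nu((E+\ep A)|_G,P_G)$. The latter tends to $\sigma_P$, because $(E+\ep A-B^-)|_G$ is ample and tends to zero.
\end{proof}

\begin{prop}\label{psef}
Let $g:X\to W$ be a projective fibration of relative dimension $n\ge1$, satisfying (a)--(c) in \ref{su}. Let $Z\subset W$ be a connected compact submanifold of codimension $\le1$, such that $\beta$ is nef on $g^{-1}(Z)$. Then $M_W|_Z$ is pseudo-effective.
\end{prop}

\begin{proof}
{\it Step 1. Normalization.}
Replace $B$ by $B-g^*B_W$ and $\gamma$ by $\gamma-B_W$. Then $B_W=0$ and $M_W=\gamma-K_W$. Let $\Sigma_1$ be the divisorial part of $\Sigma$, and include $Z$ in it if $Z$ is a divisor. We may assume that $\Supp B\cup g^{-1}(\Sigma_1)$ is snc. We apply Construction \ref{con}, so $\eta\in M_W$. Put $N=\sum e_PP$. By (c) and Lemma \ref{current},
\begin{equation}\label{small}
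E^h-N\to0\quad(\ep\to0).
\end{equation}

Let $q$ be a very general point of $\Sigma_1\cap U_\ep$. Over a small ball around $q$, write $\Sigma_1=\{t=0\}$, $g^*\Sigma_1=\sum w_iP_i$ and $b_i=\mult_{P_i}B$. Since $B_W=0$, we have $b_i\le1-w_i\le 0$ for all $i$, and $b_i=1-w_i$ for some index, say $i=0$. Define $x_i$ by
$$
\nu(T_\ep,P_i)=\mult_{P_i}E+x_iw_i .
$$
We claim that $|x_i|\le\delta$, where $\delta=\delta(\ep)$ is independent of $q$ and tends to $0$ with $\ep$.

\smallskip
{\it Step 2. We have $x_0\ge0$.}
Near a general point of $P_0$, choose coordinates $(z_0,z',y)$ with $t=z_0^{w_0}$, where $y$ gives coordinates on $\Sigma_1$. There $E=(w_0-1)P_0$ and $\Delta=0$. A generator of $K_{X/W}$ restricts to $z_0^{1-w_0}dz'$ on the fibers. Hence a section $s$ with $\|s\|\le1$ satisfies
$$
|z_0|^{2(1-w_0)}\int|s|^{2/m}|dz'|^2\le C_\ep .
$$
The mean value inequality gives $\psi\le(w_0-1)\log|z_0|^2+O(1)$, so $x_0\ge0$.

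\smallskip
{\it Step 3. We have $\min x_i\le0$.}
Suppose that all $x_i\ge c>0$. Then $e^\psi\le C|s_{E^v}|^2|t|^{2c}$ locally over the ball. Comparing $\psi$ with a section of norm one, we get
$$
1\le\int_G\frac{e^\psi h_L}{|s_\Delta|^2}
$$
for general $G$. Multiply by $|t|^{-2}$ and integrate over a smaller ball. The left side diverges. The right side is bounded by the integral of a volume form on $X$ with poles along $\Delta-E^v+(1-c)g^*\Sigma_1$. This divisor is snc, its horizontal coefficients are $<1$, and its coefficient along $P_i$ is at most $b_i+(1-c)w_i<1$. So the right side converges, a contradiction.

\smallskip
{\it Step 4. Comparison of the components.}
Over the ball, the current
$$
T_\ep-[E^v]-[N]-\sum x_jw_j[P_j]
$$
is positive and has no mass on the $P_j$. As $q$ is very general, Siu's theorem shows that its Lelong number vanishes at some point of each $F_i=P_i\cap X_q$. By (N3),
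$$
\Big(\sum\nolimits_jx_jw_jP_j\Big)\cdot F_i\cdot\w^{n-1}
\le(E^h-N+\ep\w)\cdot F_i\cdot\w^{n-1}.
$$
By \eqref{small}, the right side tends to $0$, uniformly in $q$. Lemma \ref{zar} and Steps 2 and 3 prove the claim.

\smallskip
{\it Step 5. Integration along the fibers.}
Let $E^{\rm ex}$ be the part of $E$ whose image in $W$ has codimension $\ge2$. By the claim,
$$
T'=T_\ep-[E^v-E^{\rm ex}]-[N]+\delta[g^*\Sigma_1]
$$
is positive on $g^{-1}(U_\ep)$. Put $v=\int_G\w^n$ and $R=v^{-1}g_*(T'\wedge\w^n)$. By the support theorem, prime divisors with image of codimension $\ge2$ do not contribute to this push-forward. Thus $R$ is a closed positive current on $U_\ep$ in the class
$$
M_W+\delta\Sigma_1+v^{-1}g_*\big((E^h-N+\ep\w)\cdot\w^n\big).
$$
This differs from $M_W$ by a combination of finitely many fixed classes, with coefficients tending to $0$. If $Z=W$, we are done.

If $Z$ is a divisor, the coefficient of $T'$ along each $P_i$ over $Z$ is at most $2\delta w_i$. Hence $0\le\nu(R,Z)\le2\delta$. Apply (N3) to $R-\nu(R,Z)[Z]$, and let $\ep\to0$. We conclude because the pseudo-effective cone of $Z$ is closed.
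\end{proof}

\section{Descent and nefness of the moduli part}

We shall deduce Theorem \ref{main} from the following statement on manifolds.

\begin{thm}\label{smooth}
Assume (a)--(d) in \ref{su}.

(1) The discriminant descends on some projective resolution $Y'\to Y$.

(2) Let $Y'$ be such a resolution and $Z\subset Y'$ a compact analytic subset. If $\beta$ is nef on $f'^{-1}(Z)$, then $M_{Y'}$ is nef on $Z$.
\end{thm}

By \eqref{MD} and (N1), we may pass to a higher resolution when proving (2).

\subsection{An upper bound for the discriminant}

No positivity is needed in this subsection. The base may have no non-constant meromorphic functions, so we produce an algebraic family over an auxiliary bundle.

\begin{prop}\label{upper}
Let $g:X\to W$ be a projective fibration of manifolds, and let $(X,B)$ be sub-lc over a dense Zariski open subset of $W$. After replacing $W$ by a projective resolution, we have $D(\pi)\ge0$ for every local model $\pi$ of $W$.
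\end{prop}

\begin{proof}
{\it Step 1. The toroidal case.}
Let $\phi:(\CX,\CD)\to(\CZ,\Xi)$ be a toroidal fibration of smooth projective varieties with reduced snc boundaries. Let $\CB$ be an $\BR$-divisor supported on $\CD$, with horizontal coefficients $\le1$. Put $\Gamma=\CD-\phi^*\Xi-\CB$. We show that every arc $c$ in $\CZ$ not contained in $\Xi$ satisfies
\begin{equation}\label{max}
\lambda_{\CX}(c)=\max_{\hat c}\frac{-\ord_{\hat c}\Gamma}{e},
\end{equation}
where $e\ge1$ and $\hat c$ runs over the lifts of $c(t^e)$ to $\CX$ not contained in $\CD$.

In toric charts, $\phi$ is given by $z_i=\xi^{a_i}$ with linearly independent exponent vectors $a_i$. The arc is given by $z_i=t^{k_i}u_i(t)$ with units $u_i$. We absorb these units by multiplying the $\xi_j$ by units in $t$. The fiber product is then defined by the binomial equations $\xi^{a_i}=t^{k_i}$.

Let $\CX_c$ be the normalization of its main component, with projection $q$ to $\CX$ and central fiber $\CX_0=\dv t$. It is toroidal, with boundary $\CD_c=(q^{-1}\CD\cup\CX_0)_{\rm red}$. Torus-invariant relative forms pull back to torus-invariant relative forms, so
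$$
K_{\CX_c/\BC}+\CD_c-\CX_0=q^*(K_{\CX/\CZ}+\CD-\phi^*\Xi).
$$
It follows that
$$
\CB^c+(1-s)\CX_0=\CD_c-(q^*\Gamma+s\CX_0).
$$
Since $(\CX_c,\CD_c)$ is lc, this divisor is sub-lc if and only if $q^*\Gamma+s\CX_0\ge0$. The least such $s$ is $\lambda_\CX(c)$, which proves \eqref{max}. The maximum is attained by arcs transversal to a suitable component of $\CX_0$ at a general point.

\smallskip
{\it Step 2. Frames.}
Write $B=\sum b_iB_i$, and let $n$ be the relative dimension. Take a $g$-very ample line bundle $H$ and an integer $k$ such that all $H^k(-B_i)$ and $K_{X/W}\otimes H^k$ are $g$-generated. Consider the direct images of these line bundles and of $H$. On a resolution $W_1\to W$, their pull-backs modulo torsion are vector bundles $\CE_l$, of ranks $r_l$.

Let $\CP$ be the fiber product over $W_1$ of the projective completions of the bundles $\mathcal{H}om(\CO^{r_l},\CE_l)$. Let $\CP^\circ\subset\CP$ be the Zariski open set of frames. The map $\rho:\CP\to W$ is proper, and general arcs in $W$ lift to general arcs in $\CP^\circ$.

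The tautological frames give sections $s_a$, $\sigma_{ij}$ and $\kappa_j$ of the pull-backs of $H$, $H^k(-B_i)$ and $K_{X/W}\otimes H^k$ to $X_\CP$. They are meromorphic, and over $\CP^\circ$ they are holomorphic and generate these bundles. Regard $\sigma_{ij}$ as a section of $H^k$, and define meromorphic functions on $X_\CP$ by
$$
x_a=\frac{s_a}{s_0},\qquad u_{ij}=\frac{\sigma_{ij}}{s_0^k},\qquad
v_j\,dx=\frac{\kappa_j}{s_0^k}.
$$
Here $x_0=1$, and $dx=dx_1\wedge\dots\wedge dx_n$ is a non-zero meromorphic relative form.

For a finite family $\xi=(\xi_j)$ of functions or relative forms, write $\dv(\xi)=\min_j\dv\xi_j$. Let $c$ be a general arc in $\CP^\circ$, and use the notation of \ref{arc} for the base change of $(X,B)$ along $\rho\circ c$. The generating property gives $\dv(x)=-\dv s_0$, $\dv(u_i)=q^*B_i+k\dv(x)$ and $\dv(v\,dx)=R+k\dv(x)$. So the base change of $B$ is
\begin{equation}\label{formula}
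\sum\nolimits_ib_i\big(\dv(u_i)-k\dv(x)\big)-\dv(v\,dx)+k\dv(x).
\end{equation}

\smallskip
{\it Step 3. An algebraic family.}
The functions $(x,u,v)$ map $X_\CP$ bimeromorphically onto a subvariety of $\CP\times\BP^N$. Flattening this subvariety gives a meromorphic map $\Phi$ from $\CP$ to the Hilbert scheme of $\BP^N$. Let $\CZ_0$ be the Zariski closure of its image, an irreducible projective variety.

The general fiber of the universal family over $\CZ_0$ is integral. On it, the coordinates $x,u,v$ are non-zero rational functions and $dx\ne0$. Indeed, these conditions are open, and they hold at $\Phi(p)$ for general $p$. Blow up the main component of the family so that the fractional ideals generated by $x$, by each $u_i$ and by $v$ become invertible.

We now apply toroidalization (\cite[Theorem 2.1]{AK}, \cite[Theorem 1.1]{ADK}). It gives a birational model $\phi:(\CX,\CD)\to(\CZ,\Xi)$ as in Step 1, such that $\CX\sm\CD$ is an open subset of the original family, disjoint from any prescribed proper closed subset. We prescribe the non-smooth locus and the zeros and poles of $x,u,v,dx$. Then \eqref{formula} defines a divisor $\CB$ on $\CX$ supported on $\CD$.

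The image of $\Phi$ is Zariski dense, so $\Phi$ lifts to a meromorphic map to $\CZ$ whose image is not contained in $\Xi$. Let $c$ be a general arc in $\CP^\circ$. The base changes of $X$ along $\rho\circ c$ and of $\CX$ along $\Phi\circ c$ are bimeromorphic. On a common resolution, both boundaries are given by \eqref{formula}; for $\CB$ this uses the invertibility of the fractional ideals. In particular, the horizontal coefficients of $\CB$ are $\le1$, and
\begin{equation}\label{same}
\lambda(\rho\circ c)=\lambda_\CX(\Phi\circ c).
\end{equation}

\smallskip
{\it Step 4. Return to $W$.}
Let $\CP'\to\CP$ resolve $\Phi$, and let $T$ be the main component of $\CX\times_\CZ\CP'$. Flatten the proper surjective map $T\to W$, and normalize. We get an equidimensional map $\tau:\ol T\to W'$ onto a projective resolution $W'$ of $W$. Let $T^\circ\subset\ol T$ be the preimage of $\CP^\circ$, and let $\ol\Gamma$ be the pull-back of $\Gamma$ to $\ol T$. For an arc in $W'$, we write $\lambda$ for the value on its image in $W$. By \eqref{max}, \eqref{same} and (A1),
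\begin{itemize}
\item[($*$)] $-\ord_{\hat c}\ol\Gamma\le\lambda(\tau\circ\hat c)$ for general arcs $\hat c$ in $T^\circ$;
\item[($**$)] for a general arc $c$ in $W'$, some $c(t^e)$ has a lift $\hat c$ to $T^\circ$ with $-\ord_{\hat c}\ol\Gamma=e\lambda(c)$.
\end{itemize}

Put $\Lambda=B_{W'}+K_{W'/W}$. We claim that $\ol\Gamma+\tau^*\Lambda\ge0$ on $T^\circ$. Let $P$ be a prime divisor meeting $T^\circ$. By equidimensionality, $\tau(P)$ is either $W'$ or a prime divisor $Q$.

In the first case, apply ($*$) and (A1) to an arc transversal to $P$ at a general point. This gives $\mult_P\ol\Gamma\ge0$. In the second case, $\tau$ has the form $(s,y,z)\mapsto(s^w,y)$ near a general point of $P$. Apply ($*$), (A1) and (A2) to the $s$-axis. This gives $-\mult_P\ol\Gamma\le w\mult_Q\Lambda$, and the claim follows.

The divisor $\ol\Gamma+\tau^*\Lambda$ is $\BR$-Cartier, so its order along arcs in $T^\circ$ is non-negative. Hence ($**$) gives $\lambda(c)\le\ord_c\Lambda$ for general arcs $c$ in $W'$. For a local model $\pi:W''\to U\subset W'$, (A2) turns this into $B_{W''}+K_{W''/W}\le\pi^*\Lambda$. This is the inequality $D(\pi)\ge0$.
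\end{proof}

\begin{rem}
Equality cannot be achieved without positivity. On $\BP^1$ times a small bidisc with coordinates $(t_1,t_2)$, take
$$
B=b_1\big(\{x=0\}+\{x=t_1\}\big)+b_2\big(\{x=1\}+\{x=1+t_2\}\big)
$$
with $1/2<b_i<1$. Then $\lambda(c)=\max_i(2b_i-1)\ord_ct_i$. If $(2b_1-1)/(2b_2-1)$ is irrational, the discriminant descends on no modification of the bidisc.
\end{rem}

\subsection{Projective fibrations}

\begin{prop}\label{proj}
Theorem \ref{smooth} holds if $f$ is projective.
\end{prop}

\begin{proof}
If $f$ is bimeromorphic, take $Y'=X$. So let the relative dimension be positive.

(1) By Proposition \ref{upper}, we may assume that $D(\pi)\ge0$ for all local models $\pi:Y'\to U$. Suppose that $D=D(\pi)\ne0$ for one of them. After shrinking $U$ and passing to a higher model, we may assume that $\pi$ is projective with snc exceptional divisor.

We first reduce to the case in which $C=\pi(\Supp D)$ is a point. Shrink $U$ around a general point of $C$, and take a submersion from $U$ to a polydisc which is an isomorphism on $C$. Restrict all the data over a very general fiber of this submersion. The spaces remain smooth by Sard's theorem. Conditions (a)--(d) are preserved, where (a) follows by adjunction. The discriminants on $U$ and $Y'$ restrict to the new discriminants, because they are computed on transversal arcs at general points. This gives the reduction.

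Now each component $Q$ of $D$ is a compact manifold. Its preimage in $X'$ maps into a fiber of $f$, so $\beta$ is nef on it. By \eqref{MD} and Proposition \ref{psef}, the class $D|_Q=M_{Y'}|_Q$ is pseudo-effective. This contradicts Lemma \ref{neg}.

(2) Let $Z'$ be an irreducible subvariety of $Z$. On some projective resolution $Y''\to Y'$ there is a compact submanifold of codimension $\le1$ mapping onto $Z'$. By (1), $M_{Y''}$ is the pull-back of $M_{Y'}$. By Proposition \ref{psef}, it is pseudo-effective on this submanifold. We conclude by (N1).
\end{proof}

\subsection{Non-uniruled fibers}

We use two results on a compact K\"ahler manifold $F$. If $F$ is not uniruled, then $K_F$ is pseudo-effective \cite[Theorem 1.1]{Ou}. If $K_F$ is numerically equivalent to an effective $\BQ$-divisor, then $\kappa(F)\ge0$ \cite[\S5]{Wa}.

\begin{prop}\label{nonuni}
Theorem \ref{smooth} holds if a very general fiber of $f$ is not uniruled.
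\end{prop}

\begin{proof}
If $f$ is bimeromorphic, take $Y'$ dominating $X$. So let the relative dimension be $n\ge1$.

\smallskip
{\it Step 1. The general fiber.}
On a very general fiber $F$ we have the equality of classes
$$
K_F+B^+|_F+\beta|_F=B^-|_F .
$$
All three terms on the left contain closed positive currents, and the right side is rigid. Hence $B^+|_F=0$, and $\beta|_F$ is the class of an effective divisor supported on $B^-|_F$. Being nef, it is zero.

Thus $K_F\equiv B^-|_F$. The classes of the components of $B^-|_F$ are linearly independent, so $B^h$ is a $\BQ$-divisor, and $B^h\le0$. Then $\kappa(F)\ge0$, and rigidity gives $K_F+B^h|_F\sim_\BQ0$.

By Baire's theorem and semicontinuity, there is one $k$ such that $k(K_X+B^h)$ has a non-zero section on every fiber over $Y\sm\Sigma$. It is numerically trivial on these fibers, hence trivial. Its direct image therefore has rank one. Taking the reflexive hull, we obtain a $\BQ$-line bundle $L$ on $Y$ and a $\BQ$-divisor $B_0$ on $X$ with
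$$
B_0^h=B^h,\qquad K_X+B_0\sim_\BQ f^*L .
$$
The divisor $V=B_0-B$ is vertical, and $\beta=V+f^*(\gamma-L)$.

\smallskip
{\it Step 2. The nef part comes from the base.}
Flatten $f$ and normalize, to get an equidimensional map $\ol X\to Y'$. Let $X'\to\ol X$ be a sufficiently high resolution, and pull back $V$ to both spaces. By (d), $V$ is nef on the fibers of $X'\to Y'$. Apply Lemma \ref{zar} to $-V$ with $\delta=0$. We find an $\BR$-divisor $D$ on $Y'$ such that no component of $V-f'^*D$ dominates a divisor of $Y'$. This difference is the pull-back of a vertical $\BR$-Cartier divisor on $\ol X$, which must vanish by equidimensionality.

Replacing $f$ by $f'$, we have $B=B_0-f^*D$ and $\beta=f^*\beta_0$, where $\beta_0=\gamma-L+D$. Consequently
\begin{equation}\label{split}
B_Y=(B_0)_Y-D,\qquad M_Y=\beta_0+\big(L-K_Y-(B_0)_Y\big),
\end{equation}
and likewise on all local models. After further blow-ups over $\Sigma$, we may assume that $\Sigma$ is an snc divisor and that $(X,B_0)$ is log smooth over $Y\sm\Sigma$.

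\smallskip
{\it Step 3. The Hodge metric.}
Let $U\subset Y$ be a small polydisc adapted to $\Sigma$, and let $k$ be sufficiently divisible. A generator of $k(L-K_Y)$ on $U$ gives a meromorphic section $\sigma$ of $kK_{X/Y}$ over $U$, with divisor $-kB_0$. Put
$$
u(y)=-\log\int_{X_y}|\sigma|^{2/k}\qquad(y\in U\sm\Sigma).
$$
These functions are the local weights of a metric on $L-K_Y$.

As in \cite{Ka} and \cite{Am04}, take the normalized cyclic cover defined by $\sigma^{1/k}$, and then its functorial resolution. The result is K\"ahler. It is smooth over $U\sm\Sigma$, since there $(X,B_0)$ is locally a product. As $B_0^h\le0$, the form $\sigma^{1/k}$ is a holomorphic $n$-form on its fibers.

Any holomorphic $n$-form in the same eigenspace of the covering group is $r\sigma^{1/k}$, where $r$ is meromorphic on $F$ and $\int_F|r|^2|\sigma|^{2/k}<\infty$. Thus $r\in H^0(F,\lceil B^-|_F\rceil)$, and this space is $\BC$ for very general $F$ by rigidity. So $\sigma^{1/k}$ generates an orthogonal holomorphic direct summand of the top Hodge bundle of the primitive cohomology. Its squared Hodge norm is a constant multiple of $e^{-u}$.

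The primitive cohomology is a real variation of Hodge structure, polarized by the K\"ahler class. The curvature of its top Hodge bundle is semi-positive, and is bounded by the square of the differential of the period map \cite[\S5]{Gr}. The period map is distance decreasing \cite[\S3]{Sc}. Hence
$$
0\le dd^cu\le C\w_P\quad\text{on } U\sm\Sigma,
$$
where $\w_P$ is the Poincar\'e metric.

\smallskip
{\it Step 4. Conclusion.}
Apply Proposition \ref{lelong} to $(X,B_0)$ and $\mu=|\sigma|^{2/k}$. The currents $\Theta=dd^cu-[(B_0)_Y]$ glue to a closed positive current in $L-K_Y-(B_0)_Y$, with no mass on $\Sigma$. By Step 3, its mass on a ball of small radius $r$ is $O(r^{2\dim Y-2}/|\log r|)$. So all its Lelong numbers vanish, and the discriminant of $(X,B_0)$ descends on $Y$. By \eqref{split}, this proves (1).

By (N3) and (N1), the class of $\Theta$ is nef on every compact analytic subset. If $\beta=f^*\beta_0$ is nef on $f^{-1}(Z)$, then $\beta_0$ is nef on $Z$. Both statements persist on higher models, so \eqref{split} proves (2).
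\end{proof}

\subsection{The general case}

A compact K\"ahler manifold has an almost holomorphic \emph{rational quotient}. Its general fiber is rationally connected, a very general fiber contains all rational curves meeting it, and its base is not uniruled (\cite[Th\'eor\`eme 2.8]{Ca}, \cite{KMM}, \cite{GHS}). We need a relative version over a non-compact base, and we include the construction. For compact spaces, projectivity statements of this kind are proved in \cite{ClH}.

\begin{lem}\label{mrc}
Let $f:X\to Y$ be a fibration of K\"ahler manifolds. After a projective modification of $X$, we can write $f=h\circ g$, where $g:X\to W$ and $h:W\to Y$ are fibrations of K\"ahler manifolds, $g$ is projective, and a general fiber of $h$ is not uniruled.
\end{lem}

\begin{proof}
{\it Step 1. The quotient.}
Consider the rationally connected compact submanifolds of smooth fibers of $f$ which have trivial normal bundle in the fiber. They include the general fibers of the rational quotient of each smooth fiber. Let $G$ be one of maximal dimension $n$.

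As $H^1(G,\CO_G)=0$, the bundle $N_{G/X}$ is trivial and has no $H^1$. So a neighborhood of $G$ in $X$ is fibered by deformations of $G$, and these lie in fibers of $f$. Let $W_0$ be the component of the relative Douady space containing them. It is proper over $Y$ by \cite[\S5]{Fu}, and its general members are smooth and rationally connected \cite{KMM}. The main component of the universal family maps onto $X$, and this map is proper and generically finite.

Let $x$ be a very general point of a general fiber $F$. Every member through $x$ lies in the fiber through $x$ of the rational quotient of $F$. By the maximality of $n$, it is equal to that fiber. Hence the map has degree one. We obtain a meromorphic map $X\dashrightarrow W_0$ over $Y$, which induces the rational quotient of a general $F$.

Make this map holomorphic by a projective modification of $X$, and flatten it. The new base $W$ is a manifold which is the image of a K\"ahler space under a proper flat map. It is therefore K\"ahler \cite{Va}. Resolving the total space gives $g:X\to W$.

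\smallskip
{\it Step 2. Higher direct images.}
We argue as in \cite[\S7]{Ko}. The sheaves $R^ig_*K_X$ are torsion-free \cite{Tk}. Hence they vanish for $i\ne n$, and the trace $R^ng_*K_X\to K_W$ is injective. It is surjective because it sends $g^*\xi\wedge\w^n$ to a non-zero constant multiple of $\xi$, for a K\"ahler form $\w$. By duality, $R^ig_*\CO_X=0$ for $i>0$. Consequently $\operatorname{Pic}(g^{-1}U)=H^2(g^{-1}U,\BZ)$ for Stein open sets $U\subset W$.

\smallskip
{\it Step 3. Projectivity.}
Let $G$ be a general fiber of $g$. We have $H^2(G,\BR)=H^{1,1}(G,\BR)$, and the image of $H^2(X,\BR)$ in it is a rational subspace containing a K\"ahler class. So some $c\in H^2(X,\BZ)$ is ample on $G$. We replace $c$ by a large multiple.

By Step 2, over each small Stein open set $U$ the class $c$ defines a line bundle $H_U$, unique up to isomorphism. Let $r>0$ be the rank of $g_*H_U$. The automorphisms of $H_U$ are units on $U$, and they act trivially on $H_U^r\otimes g^*(\det g_*H_U)^{-1}$. These line bundles therefore glue to a line bundle $H$ on $X$.

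The map $X\dashrightarrow\BP(g_*H)$ is an embedding over a neighborhood of $g(G)$, so it is bimeromorphic onto its image. A projective resolution of the image dominates $X$, and we replace $X$ by it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Factor $f=h\circ g$ as in Lemma \ref{mrc}, with $\Supp B$ snc. Conditions (a), (b) and (d) hold for $g$, with $h^*\gamma$ in place of $\gamma$.

\smallskip
{\it Step 1. Rigidity on the fibers of $g$.}
We play the positivity of the relative adjoint class against the canonical class of the rational quotient, as in Zhang's work on nef anticanonical divisors \cite{Zh}.

Let $y\in Y$ be very general, and consider $g_y:F=X_y\to W_y$. By \cite{Ou}, $K_{W_y}$ contains a closed positive current $T_K$. Apply Construction \ref{con} to $g_y$, with $Z=W_y$ and $\gamma=0$. By Lemma \ref{current}, the classes of the positive currents $T_\ep+g_y^*T_K$ tend to $B^-|_F$. For a $g_y$-horizontal component $P$ of $B^-|_F$, rigidity and lower semicontinuity give
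$$
\mult_P(B^-|_F)=\nu(B^-|_F,P)\le\lim_{\ep\to0}e_P=\sigma_P .
$$
So $B^-$ is rigid on a very general fiber of $g_y$. Since $y$ is very general, such a fiber can be used to compute the numbers $\sigma_P$ for $g$ itself. Hence (c) holds for $g$.

By Proposition \ref{proj}, we may now assume that the discriminant of $(X,B)$ descends on $W$. We have
$$
K_W+B_W+M_W=h^*\gamma ,
$$
and $M_W$ is nef on every fiber of $h$. Thus $(W,B_W,M_W)$ satisfies (a) and (d) with respect to $h$. It satisfies (b) by Lemma \ref{compose}.

\smallskip
{\it Step 2. Rigidity on the fibers of $h$.}
Flatten $g$ and resolve, to get $g':X'\to W'$ and $p:X'\to X$. Every prime divisor of $X'$ whose image in $W'$ has codimension $\ge2$ is then $p$-exceptional.

Let $P\subset X'$ dominate a prime divisor $Q\subset W'$, and put $w=\mult_Pg'^*Q$. By the definition of the discriminant,
$$
\mult_PB'\le1-w+w\mult_QB_{W'}\le w\mult_QB_{W'} .
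$$
It follows that $g'^*B_{W'}^-\le p^*B^-+\Gamma$ for an effective $p$-exceptional divisor $\Gamma$. Restrict this inequality over a very general $y\in Y$. By the two parts of Lemma \ref{rigid}, the divisor $B_{W'}^-|_{W'_y}$ is rigid. We replace $g$ by $g'$, so that (c) holds for $h$.

\smallskip
{\it Step 3. Conclusion.}
Proposition \ref{nonuni} applies to $h$ and $(W,B_W,M_W)$. By Lemma \ref{compose}, its discriminants and moduli parts are those of $f$. This proves (1).

For (2), pass to the induced models $X'\to W'\to Y'$. If $\beta$ is nef on the preimage of $Z$ in $X'$, then $M_{W'}$ is nef on the preimage of $Z$ in $W'$, by Proposition \ref{proj}. Hence $M_{Y'}$ is nef on $Z$, by Proposition \ref{nonuni}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a projective resolution $Y_0\to Y$, and blow up $\wt X$ so that it maps to $Y_0$. Conditions (a), (b) and (d) of \ref{su} follow from (4), (2) and (3). By (1), $\wt B^-$ is exceptional over $X$. A general fiber of $f$ is normal, so (c) follows from Lemma \ref{rigid}\,(1).

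Theorem \ref{smooth}\,(1) and \eqref{MD} give (i), and we may take $\Supp B_{Y'}$ snc. Theorem \ref{smooth}\,(2), applied to the fibers of $Y'\to S$, gives (ii).

Each prime divisor $Q\subset Y$ is dominated by a prime divisor of $X$, whose coefficient in $B$ is non-negative. Hence $a_Q\le1$, and $B_Y\ge0$. Finally, if $(\wt X,\wt B)$ is sub-lc (resp.\ sub-klt), then $a_Q\ge0$ (resp.\ $a_Q>0$) for every prime divisor $Q\subset Y'$. So the coefficients of $B_{Y'}$ are $\le1$ (resp.\ $<1$).
\end{proof}

\section{On metrics on the moduli part and singularities of the base}

We first combine descent with Proposition \ref{lelong}.

\begin{thm}\label{metric}
In Theorem \ref{main}, suppose that the coefficients in (2) are $<1$, and that $\beta$ contains a closed positive current $T$ all of whose Lelong numbers vanish. Then $M_{Y'}$ contains such a current too.
\end{thm}

\begin{proof}
The hypothesis on $T$ is preserved by modifications. So we may assume that we are in \ref{su}, that $\Supp B$ is snc, and that the discriminant descends on $Y$. Choose a smooth form $\eta\in\gamma-K_Y$. By (a), there is a relative volume form $\mu=e^{-\vph}|s_B|^{-2}|\kappa|^2$ with $dd^c\vph=T-f^*\eta$. Let $u=-\log\int_{X_y}\mu$. It is finite almost everywhere, by Lemma \ref{holder} and Fubini's theorem.

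Let $\chi$ be a potential of $\eta$ on a ball in $Y\sm\Sigma$. Over this ball, put $E=\lceil B^-\rceil$. The metric $e^{-\vph-f^*\chi}|s_{B+E}|^{-2}$ on the line bundle $E-K_{X/Y}$ has curvature $T+[B+E]\ge0$. By (c) and semicontinuity, $H^0(X_y,E)=\BC s_E$ for general $y$. So the weight in Theorem \ref{bergman}, for $m=1$, is $\log|s_E|^2+f^*(u+\chi)$.

Hence $u$ agrees almost everywhere on $Y\sm\Sigma$ with an $\eta$-psh function. By Proposition \ref{lelong}, the current $\eta+dd^cu-[B_Y]\in M_Y$ is positive, and its Lelong numbers vanish.
\end{proof}

The first part of the following corollary uses the non-compact case $S=Y$ of Theorem \ref{main}.

\begin{cor}\label{anti}
Let $(X,B)$ be a K\"ahler klt pair, and let $f:X\to Y$ be a fibration.

(1) If $-(K_X+B)$ is nef on every fiber of $f$, then each point of $Y$ has a neighborhood $U$ with an effective $\BR$-divisor $\Delta$ such that $(U,\Delta)$ is klt. In particular, $Y$ has rational singularities.

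(2) If $X$ and $Y$ are compact K\"ahler and $-(K_X+B)$ is nef, then $Y$ carries a generalized klt pair $(Y,B_Y+M)$ whose log canonical class is zero.
\end{cor}

\begin{proof}
Let $\beta$ be the pull-back of $-(K_X+B)$ to a log resolution, and let $\gamma=0$. For (2), apply Theorem \ref{main} with $S$ a point. For (1), we may assume that $Y$ is Stein, hence K\"ahler, and apply it with $S=Y$. We obtain a generalized klt pair on $Y$. By \cite[Theorem 1.5]{HP}, the underlying space of a generalized klt pair has rational singularities and locally carries a klt boundary.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[ADK]{ADK}
D.~Abramovich, J.~Denef and K.~Karu, {\it Weak toroidalization over non-closed fields}, Manuscripta Math.\ {\bf 142} (2013) 257--271.

\bibitem[AK]{AK}
D.~Abramovich and K.~Karu, {\it Weak semistable reduction in characteristic 0}, Invent.\ Math.\ {\bf 139} (2000) 241--273.

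\bibitem[Am99]{Am99}
F.~Ambro, {\it The adjunction conjecture and its applications}, arXiv:math/9903060.

\bibitem[Am04]{Am04}
F.~Ambro, {\it Shokurov's boundary property}, J.\ Differential Geom.\ {\bf 67} (2004) 229--255.

\bibitem[BP]{BP}
B.~Berndtsson and M.~P\u{a}un, {\it Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math.\ J.\ {\bf 145} (2008) 341--378.

\bibitem[BCHM]{BCHM}
C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, {\it Existence of minimal models for varieties of log general type}, J.\ Amer.\ Math.\ Soc.\ {\bf 23} (2010) 405--468.

\bibitem[Bo]{Bo}
S.~Boucksom, {\it Divisorial Zariski decompositions on compact complex manifolds}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ {\bf 37} (2004) 45--76.

\bibitem[Ca]{Ca}
F.~Campana, {\it Orbifoldes, vari\'et\'es sp\'eciales et classification des vari\'et\'es k\"ahl\'eriennes compactes}, arXiv:math/0402242.

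\bibitem[Cao]{Cao}
J.~Cao, {\it Ohsawa--Takegoshi extension theorem for compact K\"ahler manifolds and applications}, Complex and symplectic geometry, Springer INdAM Ser.\ {\bf 21} (2017) 19--38.

\bibitem[CaH]{CaH}
J.~Cao and A.~H\"oring, {\it Rational curves on compact K\"ahler manifolds}, J.\ Differential Geom.\ {\bf 114} (2020) 1--39.

\bibitem[ClH]{ClH}
B.~Claudon and A.~H\"oring, {\it Projectivity criteria for K\"ahler morphisms}, arXiv:2404.13927.

\bibitem[CT]{CT}
T.~Collins and V.~Tosatti, {\it A singular Demailly--P\u{a}un theorem}, C.\ R.\ Math.\ Acad.\ Sci.\ Paris {\bf 354} (2016) 91--95.

\bibitem[DHP]{DHP}
O.~Das, C.~D.~Hacon and M.~P\u{a}un, {\it On the 4-dimensional minimal model program for K\"ahler varieties}, Adv.\ Math.\ {\bf 443} (2024).

\bibitem[De]{De}
J.-P.~Demailly, {\it Regularization of closed positive currents and intersection theory}, J.\ Algebraic Geom.\ {\bf 1} (1992) 361--409.

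\bibitem[DP]{DP}
J.-P.~Demailly and M.~P\u{a}un, {\it Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann.\ of Math.\ {\bf 159} (2004) 1247--1274.

\bibitem[Fa]{Fa}
C.~Favre, {\it Note on pull-back and Lelong number of currents}, Bull.\ Soc.\ Math.\ France {\bf 127} (1999) 445--458.

\bibitem[Fi]{Fi}
S.~Filipazzi, {\it On a generalized canonical bundle formula and generalized adjunction}, Ann.\ Sc.\ Norm.\ Super.\ Pisa Cl.\ Sci.\ {\bf 21} (2020) 1187--1221.

\bibitem[Fu]{Fu}
A.~Fujiki, {\it Closedness of the Douady spaces of compact K\"ahler spaces}, Publ.\ Res.\ Inst.\ Math.\ Sci.\ {\bf 14} (1978) 1--52.

\bibitem[FG]{FG}
O.~Fujino and Y.~Gongyo, {\it On the moduli b-divisors of lc-trivial fibrations}, Ann.\ Inst.\ Fourier {\bf 64} (2014) 1721--1735.

\bibitem[GT]{GT}
Y.~Gongyo and S.~Takayama, {\it On twisted Kawamata's semi-positivity and finite generation of generalized canonical rings}, arXiv preprint, April 2024.

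\bibitem[GHS]{GHS}
T.~Graber, J.~Harris and J.~Starr, {\it Families of rationally connected varieties}, J.\ Amer.\ Math.\ Soc.\ {\bf 16} (2003) 57--67.

\bibitem[Gr]{Gr}
P.~Griffiths, {\it Periods of integrals on algebraic manifolds, III}, Publ.\ Math.\ IH\'ES {\bf 38} (1970) 125--180.

\bibitem[HP]{HP}
C.~D.~Hacon and M.~P\u{a}un, {\it On the canonical bundle formula and adjunction for generalized K\"ahler pairs}, arXiv:2404.12007.

\bibitem[HX]{HX}
C.~D.~Hacon and L.~Xie, {\it On the K\"ahler MMP and the transcendental base-point-free theorem}, arXiv:2607.24986.

\bibitem[Ha1]{Ha1}
K.~Hashizume, {\it On generalized canonical bundle formula and boundedness of complements in complex analytic setting}, arXiv:2603.17485.

\bibitem[Ha2]{Ha2}
K.~Hashizume, {\it Addendum: On generalized canonical bundle formula and boundedness of complements in complex analytic setting}, arXiv:2606.30983.

\bibitem[Hi]{Hi}
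H.~Hironaka, {\it Flattening theorem in complex-analytic geometry}, Amer.\ J.\ Math.\ {\bf 97} (1975) 503--547.

\bibitem[Ji]{Ji}
Z.~Jiang, {\it An approach to the abundance conjecture for K\"ahler varieties via algebraic reduction}, arXiv:2604.03879.

\bibitem[Ka]{Ka}
Y.~Kawamata, {\it Subadjunction of log canonical divisors, II}, Amer.\ J.\ Math.\ {\bf 120} (1998) 893--899.

\bibitem[Ki]{Ki}
D.~Kim, {\it Canonical bundle formula and degenerating families of volume forms}, arXiv:1910.06917.

\bibitem[Ko]{Ko}
J.~Koll\'ar, {\it Higher direct images of dualizing sheaves, I}, Ann.\ of Math.\ {\bf 123} (1986) 11--42.

\bibitem[KMM]{KMM}
J.~Koll\'ar, Y.~Miyaoka and S.~Mori, {\it Rationally connected varieties}, J.\ Algebraic Geom.\ {\bf 1} (1992) 429--448.

\bibitem[OA]{OA}
OpenAI, {\it B-semiampleness for compact log-smooth K\"ahler fibrations}, preprint, September 2026, github.com/openai/math.

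\bibitem[Ou]{Ou}
W.~Ou, {\it A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.

\bibitem[Pa]{Pa}
M.~P\u{a}un, {\it Sur l'effectivit\'e num\'erique des images inverses de fibr\'es en droites}, Math.\ Ann.\ {\bf 310} (1998) 411--421.

\bibitem[PT]{PT}
M.~P\u{a}un and S.~Takayama, {\it Positivity of twisted relative pluricanonical bundles and their direct images}, J.\ Algebraic Geom.\ {\bf 27} (2018) 211--272.

\bibitem[Sc]{Sc}
W.~Schmid, {\it Variation of Hodge structure: the singularities of the period mapping}, Invent.\ Math.\ {\bf 22} (1973) 211--319.

\bibitem[Ta]{Ta}
S.~Takayama, {\it Singularities of $L^2$-metric in the canonical bundle formula}, Amer.\ J.\ Math.\ {\bf 144} (2022) 1725--1743.

\bibitem[Tk]{Tk}
K.~Takegoshi, {\it Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper K\"ahler morphisms}, Math.\ Ann.\ {\bf 303} (1995) 389--416.

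\bibitem[Va]{Va}
J.~Varouchas, {\it K\"ahler spaces and proper open morphisms}, Math.\ Ann.\ {\bf 283} (1989) 13--52.

\bibitem[Wa]{Wa}
J.~Wang, {\it On the Iitaka conjecture $C_{n,m}$ for K\"ahler fibre spaces}, Ann.\ Fac.\ Sci.\ Toulouse Math.\ {\bf 30} (2021) 813--897; arXiv:1907.06705.

\bibitem[Zh]{Zh}
Q.~Zhang, {\it On projective varieties with nef anticanonical divisors}, Math.\ Ann.\ {\bf 332} (2005) 697--703.

\end{thebibliography}
\end{document}
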